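\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GL}{\mathbf{GL}}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On the maximal Waring rank of cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Waring rank of a cubic form is the least number of cubes of linear forms that add up to it.
Special cubics can have larger rank than general ones, and the best available upper bound has been about twice the generic rank.
We prove that the maximal rank exceeds the generic rank by at most an absolute constant, independent of the number $n$ of variables.
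Thus the maximal rank is $n^2/6+n/2+O(1)$, and only boundedly many high rank loci are nonempty.
The same bound holds for all typical ranks of real cubic forms.
\end{abstract}

\maketitle

\section{Introduction}

Every complex quadratic form in $n$ variables is a sum of $n$ squares, and a general one needs all $n$.
For cubic forms the general case is also understood.
By the Alexander--Hirschowitz theorem \cite{AH}, a general cubic in $n$ variables is a sum of
\[
  g_n=\left\lceil \frac{(n+1)(n+2)}{6}\right\rceil
\]
cubes of linear forms and no fewer, with the single exception $g_5=8$.
But special cubics may need more.
The maximal rank $m_n$ is $3,5,7$ for $n=2,3,4$, while the generic rank is $2,4,5$.
We ask how large $m_n-g_n$ can become.

Upper bounds of size $n^2/2+O(n)$ for $m_n$ are contained in \cite{Jel,BD}.
Blekherman and Teitler \cite{BT} proved $m_n\le 2g_n$.
Buczy\'nski, Han, Mella, and Teitler \cite{BHMT} studied the closures $W_r$ of the sets of points of rank $r>g_n$, showed that they form a chain, and deduced $m_n\le 2g_n-1$.
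To our knowledge this is the best bound in the literature for large $n$.
It leaves room for a chain of about $n^2/6$ high rank loci.
Long chains do occur elsewhere.
As the degree grows, the ratio of maximal to generic rank tends to $2$ for binary forms and to $3/2$ for ternary forms \cite{DP}.

For cubics we show that the chain has bounded length.

\begin{theorem}\label{thm_main}
There is an absolute constant $C$ such that, over any algebraically closed field of characteristic zero and for every $n$,
\[
  g_n\le m_n\le g_n+C .
\]
In particular $m_n=n^2/6+n/2+O(1)$, and $W_r$ is empty for $r>g_n+C$.
\end{theorem}

Over the real numbers a rank is \emph{typical} if it is attained on a nonempty Euclidean open set.
The typical ranks are consecutive integers \cite{BBO}, starting at $g_n$ and not exceeding $2g_n$ \cite{BT}.

\begin{theorem}\label{thm_real}
There is an absolute constant $C$ such that every typical rank of real cubic forms in $n$ variables is at most $g_n+C$.
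In particular the number of typical ranks is bounded independently of $n$.
\end{theorem}

Our constants are very large.
We do not decide whether $m_n=g_n$ for large $n$, and Theorem~\ref{thm_real} says nothing about the maximal real rank.

The closest earlier result is due to Buczy\'nski and Micha{\l}ek \cite{BM}.
They prove that the maximal tensor rank in format $n\times n\times n$ is $n^2/3+O(n^{3/2})$.
Their starting point is that a decomposition of zero into $r$ terms, at which the addition map has surjective differential, bounds every rank by $r$.
We build on this idea, but by itself it cannot give Theorem~\ref{thm_main}.
Indeed $\GL_n$ acts freely on such decompositions of the zero cubic, so $rn\ge\binom{n+2}{3}+n^2$, and about $n$ cubes are lost.

To recover them we must spend nearly all $n^2$ parameters of a change of coordinates on the given cubic $F$.
In Section~\ref{sect_reduction} we reduce to cubics whose polar quadrics are far from degenerate.
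In Section~\ref{sect_absorbing} we introduce \emph{absorbing subspaces}, a relative version of the criterion of \cite{BM} that is stable under degeneration, and we construct a large one.
In Section~\ref{sect_sparse} we find a sparse linear system, with polars of $F$ as coefficients, which determines about $n/3$ vectors up to $O(n)$ parameters.
In Section~\ref{sect_proof} we complete these vectors to a basis in which the orbit of $F$ meets an absorbing subspace transversally.

\section{Background}

\subsection{Conventions}

We work over $\kk=\CC$ or $\kk=\RR$, so every scalar is a cube.
Theorem~\ref{thm_main} for other fields follows from the complex case by the Lefschetz principle.
Dimension counts are made over $\CC$.
\emph{General} points are $\kk$-points of a nonempty Zariski open subset of a vector space; they are dense in the Euclidean topology.
Limits are Euclidean.

Let $V$ be an $n$-dimensional space of linear forms.
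A product of subspaces of the symmetric algebra of $V$ means the span of all products.
Thus $\ell^2V$ is the tangent space at $\ell^3$ to the cone of cubes.
We put
\[
  h(n)=\frac{n(n+3)}{6}<g_n .
\]

\subsection{Polars}

We identify $F\in S^3V$ with the symmetric trilinear form $F(\alpha,\beta,\gamma)=\partial_\alpha\partial_\beta\partial_\gamma F$ on $V^*$.
The \emph{polar} of $\alpha\in V^*$ is the quadric $\partial_\alpha F$.
For a subset $\Gamma\subseteq V^*$ let
\[
  \ker\Gamma=\{\gamma\in V^* : F(\Gamma,\gamma,V^*)=0\}
\]
be the common kernel of its polars.
By symmetry, $\Gamma'\subseteq\ker\Gamma$ if and only if $\Gamma\subseteq\ker\Gamma'$.

\subsection{Cubics in six and nine variables}

We use two steps from Brambilla and Ottaviani's proof of the Alexander--Hirschowitz theorem.
Working with three variables at a time is also their idea.

\begin{lemma}[\cite{BO}]\label{lem_BO}
Let $B,B',B''$ be independent three-dimensional spaces of linear forms.
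\begin{enumerate}
\item Let $U=B\oplus B'$, let $e_1,\dotsc,e_6$ be the union of bases of $B$ and $B'$, and let $\ell_1,\ell_2,\ell_3\in U$ be general. Then
\[
 S^3U=S^3B+S^3B'+\sum e_i^2U+\sum\ell_i^2U .
\]
\item Let each of $\Lambda\subset B'B''$, $\Lambda'\subset BB''$, $\Lambda''\subset BB'$ be spanned by three general products. Then $B\Lambda+B'\Lambda'+B''\Lambda''=BB'B''$.
\end{enumerate}
\end{lemma}

Passing to annihilators, (1) is \cite[Proposition~5.3]{BO} for $\PP^5$, and (2) is \cite[Proposition~5.2]{BO} for $\PP^8$.

\section{Reduction to robust cubics}\label{sect_reduction}

\begin{definition}
A cubic $F$ in $n$ variables is \emph{robust} if, over $\CC$,
the polar of every $\alpha\ne0$ has rank at least $0.3n$,
and $\dim\ker\Gamma\le0.4n$ for every subspace $\Gamma\subseteq V^*$ of dimension $11$.
\end{definition}

\begin{theorem}\label{thm_robust}
There is an absolute constant $C_0$ such that every robust cubic in $n$ variables over $\kk$ is a sum of at most $h(n)+C_0$ cubes over $\kk$.
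\end{theorem}

The proof is in Section~\ref{sect_proof}.
Here we deduce Theorems~\ref{thm_main} and~\ref{thm_real}.
The next lemma is the symmetric form of a classical argument, see \cite{AS}.

\begin{lemma}\label{lem_pencils}
Any $2s+1$ complex quadrics in $p$ variables lie in the span of $(s+1)p$ squares of linear forms.
\end{lemma}

\begin{proof}
Choose coordinates in which the first quadric lies in the span of the $x_i^2$, and split the others into pairs $q,q'$.
For small $\epsilon\ne0$ the pencil spanned by $\sum x_i^2+\epsilon q$ and $\sum i x_i^2+\epsilon q'$ has $p$ distinct eigenvalues.
So it lies in the span of $p$ squares.
Together with the $x_i^2$, these span $q$ and $q'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $F\in S^3V$ be a complex cubic that is not robust.
Then there is a subspace $\Gamma\subseteq V^*$ of dimension $j$ whose polars lie in the span of $\rho$ squares, where either $j=1$ and $\rho\le0.3n$, or $j=11$ and $\rho\le6\cdot0.6n$ by Lemma~\ref{lem_pencils}.
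In both cases $\rho\le jn/3-n/30$.

Write $V=A\oplus B$ with $B=\Gamma^\perp$.
Projecting the squares to $S^2B$, we find $a_i\in A$ and $v_i\in B$ with
\[
  F\equiv\sum_{i=1}^{\rho}3a_iv_i^2\equiv\sum_{i=1}^{\rho}(a_i+v_i)^3 \pmod{S^3B+A^2V}.
\]
An element of $A^2V$ is a sum of at most $\binom{12}{2}=66$ forms $a^2\ell$, each of rank at most $3$.
Hence $\rank F\le m_{n-j}+\rho+198$.
Since $h(n)-h(n-j)\ge jn/3-15$, for all large $n$ we get
\[
  \rank F-h(n)\le m_{n-j}-h(n-j).
\]
With Theorem~\ref{thm_robust}, induction shows that $m_n-h(n)$ is bounded above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_real}]
For fixed $\alpha\neq0$ the map $F\mapsto\partial_\alpha F$ is onto $S^2V$, and quadrics of corank at least $c$ have codimension $\binom{c+1}{2}$.
As $[\alpha]$ varies in $\PP^{n-1}$, a general cubic has no such polar of corank at least $\sqrt{2n}$.
So for large $n$ a general cubic is robust.
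Every nonempty open set of real cubics then contains a robust one, and Theorem~\ref{thm_robust} applies.
\end{proof}

\section{Absorbing subspaces}\label{sect_absorbing}

\subsection{General results}

Let $\psi\colon\Omega\to S^3V$ be an analytic map on an open subset of a $\kk$-vector space.
We say that $\psi$ \emph{meets} a linear subspace $L\subseteq S^3V$ \emph{transversally} if the composition $\Omega\to S^3V/L$ has at least one zero at which its differential is surjective.
By the implicit function theorem, such a zero persists when the composition is deformed slightly.

\begin{definition}
A linear subspace $L\subseteq S^3V$ is \emph{$r$-absorbing} if every $\psi$ that meets $L$ transversally takes some value of rank at most $r$.
\end{definition}

The zero subspace is $0$-absorbing, and the notion is $\GL(V)$-invariant.
If the orbit map of $F$ meets an $r$-absorbing subspace transversally, then $\rank F\le r$.

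\begin{lemma}\label{lem_rules}
Let $L$ be $r$-absorbing.
\begin{enumerate}
\item Every subspace of $L$ is $r$-absorbing.
\item If $\ell_1^3+\dotsb+\ell_s^3\in L$, then $L+\sum\ell_i^2V$ is $(r+s)$-absorbing.
\item Let $L_1,L_2,\dotsc$ be $r$-absorbing. Then the space of limits of convergent sequences $G_i\in L_i$ is $r$-absorbing.
\item Give integer weights to a basis of $V$, and split $S^3V=S_{\le c}\oplus S_{>c}$ by weight.
If $L+S_{>c}=S^3V$ and $L'\subseteq L$ is a graded subspace, then $L'+S_{\le c}$ is $r$-absorbing.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A map that meets a subspace of $L$ transversally also meets $L$ transversally.

(2) Suppose $\psi$ meets $L+\sum\ell_i^2V$ transversally.
For $\epsilon\neq0$ define, on $\Omega\times V^s$,
\[
  \Psi_\epsilon(p,v)=\psi(p)-\epsilon^{-1}\sum(\ell_i+\epsilon v_i)^3 .
\]
Modulo $L$ this family extends analytically to $\epsilon=0$, with value $\psi(p)-3\sum\ell_i^2v_i$.
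The latter map meets $L$ transversally, hence so does $\Psi_\epsilon$ for small $\epsilon\ne0$.
So some $\Psi_\epsilon(p,v)$ has rank at most $r$, and then $\rank\psi(p)\le r+s$.

(3) After passing to a subsequence, the $L_i$ converge in a Grassmannian to a subspace containing all the limits.
A map that meets this subspace transversally meets $L_i$ transversally for large $i$.
Now use (1).

(4) Every monomial of weight at most $c$ is the lowest weight part of an element of $L$.
Apply (3) to the translates of $L$ by the one-parameter subgroup given by the weights.
\end{proof}

We refer to (2) as \emph{adding the points} $\ell_i$, at \emph{cost} $s$.
The case $L=0$ and $\sum \ell_i^2V=S^3V$ is the criterion of \cite{BM} for cubics.

\subsection{A large absorbing subspace}\label{sect_model}

Let $V=A\oplus B$ and $B=B_1\oplus\dotsb\oplus B_k$, where the \emph{block} $B_t$ has basis $y_t,z_{t1},z_{t2}$.
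Put $Z_t=\langle z_{t1},z_{t2}\rangle$, $Z=\bigoplus Z_t$, and $Y=\langle y_1,\dotsc,y_k\rangle$.
Let
\[
  A=A_0\oplus X_*\oplus X\oplus X',\qquad \dim X_*=3,\qquad \dim X=\dim X'=K\ge1 .
\]
Given a graph on $\{1,\dotsc,k\}$, write $t\sim u$ if $t$ and $u$ are equal or adjacent, and put $E=\sum_{t\sim u}B_tB_u$.
Define
\[
  L_*=S^3B+A^2V+AE+A_0B^2+AZ^2+X_*Y^2+X'YZ .
\]

\begin{proposition}\label{prop_large}
For every $\Delta$ there is an odd number $a_0(\Delta)$ with the following property.
If $\dim A_0=a_0(\Delta)$ and the graph has degrees at most $\Delta$, then $L_*$ is $r$-absorbing with
\[
  r\le h(n)-(K-1)k+O(1).
\]
The implied constant depends only on $\Delta$ and $K$.
\end{proposition}

\begin{proof}
Group the indices into \emph{couples} $\{1,2\},\{3,4\},\dotsc$, leaving $k$ in a group of its own if it is odd.
Enlarge the graph so that $t\sim u$ whenever their groups are equal or joined by an edge.
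This enlarges $L_*$ and keeps the degrees at most $4\Delta+1$.

Choose general $p_{it},p'_{it}\in B_t$ for $i=1,2,3$ and all $t$.
Viewing indices as scalars, put
\[
  b_i(t,u)=p_{it}+u\,p'_{it}\in B_t .
\]
Let $\tilde A$ be the span of $A$, of $B_k$, and of the $18$ linear forms $\sum_u u^jp_{iu}$ and $\sum_u u^jp'_{iu}$ with $0\le j\le2$.
Its dimension is bounded.
Adding points $\pm\ell$ whose squares span $\tilde A^2$, we see that $\tilde A^2V$ is $O(1)$-absorbing.
We modify this subspace in three steps, always writing $L$ for the current one.
We take $A_0=A_1\oplus\dotsb\oplus A_N\oplus X_*'$, where $\dim A_l=2$, $\dim X_*'=3$, and $N=N(\Delta)$ is fixed in Step~1.

\smallskip
\emph{Step 1: neighbouring blocks.}
We use the following rule.
Suppose that $L\supseteq\tilde A^2V$ and that we have a list of $s$ pairs $(a_q,v_q)\in A\times B$.
Assume $\sum a_qv_q^2\in L$, and that each $v_q$ occurs at least twice in the list.
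Then at cost $s$ we may replace $L$ by
\begin{equation}\label{eq_rule}
  L+\sum_q\bigl(\tilde Av_q^2+\langle v_q^3\rangle+a_qv_qV\bigr).
\end{equation}
To see this, choose nonzero scalars $\mu_q$ with $\sum\mu_q^3v_q^3=0$, and add the points $\mu_q^{-2}a_q+\epsilon\mu_qv_q$.
Their cubes add up to $3\epsilon^2\sum a_qv_q^2$ modulo $A^2V$, so this is allowed.
Multiplying their squares by $\tilde A$, by $v_q$, and by $w\in V$, we obtain in turn $\tilde Av_q^2$, $v_q^3$, and $2a_qv_qw+\epsilon\mu_q^3v_q^2w$.
Let $\epsilon\to0$ and use Lemma~\ref{lem_rules}(3).

A \emph{layer} uses one summand $A_l$, a new one for each layer.
It consists of planes $P_t\subset B_t$, vectors $a_t\in A_l$ such that $a_t,a_u$ are independent whenever $t\not\sim u$, and $2k$ pairs $(a,v)$ whose products $av$ span $\sum_t a_tP_t$.
Unless we say otherwise, each $P_t$ is a coordinate plane and the pairs are $(a_t,e)$ for the two basis vectors $e\in P_t$.

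Begin with three layers that use the three coordinate planes of every block.
Each basis vector $e$ of $B$ then occurs in two pairs $(a,e)$ and $(a',e)$.
Append the $3k$ pairs $(-a-a',e)$.
The sum $\sum a_qv_q^2$ is now zero, and \eqref{eq_rule} puts all $\tilde Ae^2$ and $e^3$ in $L$.

From now on we add layers two at a time, with the same vectors $v$, so that every $v$ is repeated.
Let $e\in B_t$ and $e'\in B_u$ be distinct basis vectors with $t\sim u$.
Take a layer with $e,e'\in P_t+P_u$ and $a_t=a_u$, and replace $e,e'$ in its list by $e+e',e-e'$.
The sum $\sum a_qv_q^2$ involves only squares of basis vectors, so it lies in $L$.
We gain $\tilde Aee'$ and $(e\pm e')^3$.
One layer can treat any set of pairs $\{e,e'\}$ that involve disjoint sets of blocks.
Each such pair shares a block with boundedly many others, so boundedly many layers treat them all.
Now $L\supseteq\tilde AE$.

Finally use layers with $P_t$ spanned by the two vectors $v=y_t$ and $v=y_t+z_{t1}+z_{t2}$.
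This supplies the last monomial of each $S^3B_t$.
Repeating layers if necessary, we may assume that their total number $N$ depends only on $\Delta$.
At cost $(2N+3)k$ we have arranged that $L$ contains $\tilde AE$, all $S^3B_t$, and $a_tP_tB$ for every layer and every $t$.

\smallskip
\emph{Step 2: the cubics in $B$.}
Add the $3k$ basis vectors of $B$ and the points $b_i(t,u)+b_i(u,t)$ for $t<u$ and $i=1,2,3$.
There are $3k+3\binom k2=h(3k)$ of them.
Modulo $\sum S^3B_t$, their cubes add up to
\[
  3\sum_{i,t}\ \sum_{u=1}^k(p_{it}+u\,p'_{it})^2(p_{iu}+t\,p'_{iu}).
\]
Expanding the square shows that the inner sum lies in $\tilde AB_t^2\subseteq L$.
So these points may be added.

For $t\ne u$ let $\Lambda_{tu}\subset B_tB_u$ be the span of the three products $b_i(t,u)b_i(u,t)$.
For any three distinct indices, the $18$ vectors $b_i(\cdot,\cdot)$ attached to their ordered pairs are jointly general.
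By Lemma~\ref{lem_BO}(1), $L$ contains every $S^3(B_t\oplus B_u)$.
So it contains all $B\Lambda_{tu}$, and Lemma~\ref{lem_BO}(2) gives $L\supseteq S^3B$.

Since $L\supseteq AE$, it also contains $A\Lambda_{tu}$.
Only four planes $P_t\subset B_t$ were used, and for each of them $P_tB_u+\Lambda_{tu}=B_tB_u$ by generality.
For $t\not\sim u$, each layer therefore gives $a_tB_tB_u$ and $a_uB_tB_u$, whose sum is $A_lB_tB_u$.
We keep only the subspace
\[
  S^3B+A^2V+AE+AB_kB+\sum_{l=1}^N A_lB^2+\sum_{t<u}A\Lambda_{tu}.
\]
It depends on $p,p'$ only through the $\Lambda_{tu}$.
Let $p'_{it}\to0$ and let $(p_{1t},p_{2t},p_{3t})\to(z_{t1},z_{t2},z_{t1}+z_{t2})$.
By Lemma~\ref{lem_rules}(3) we may assume from now on that
\[
  \Lambda_{tu}=\langle z_{t1}z_{u1},\ z_{t2}z_{u2},\ z_{t1}z_{u2}+z_{t2}z_{u1}\rangle ,
\]
a hyperplane in $Z_tZ_u$.
If $k$ is odd, we now declare $k$ adjacent to every index; then $AE\subseteq L$ still holds.

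\smallskip
\emph{Step 3: the remaining part of $A$.}
As $L$ contains $S^3B+A^2V+AE$, we have
\begin{equation}\label{eq_row}
  \text{if $a\in A$, $v\in B$, $v^2\in E$, then we may add $avB$ to $L$ at cost $1$.}
\end{equation}
Indeed, add the point $a+v$.

Give weight $1$ to $Y$, weight $-1$ to $X'\oplus X'_*$, and weight $0$ to the other summands of $V$.
Write $M=L+S_{>0}$.
We will make $M=S^3V$.
For this it is enough that, for all $t\not\sim u$, $M$ contains
\[
  (X_*+X_*'+X+X')Z_tZ_u\quad\text{and}\quad(X_*'+X')y_tZ_u .
\]
Fix bases $x_{*i}$, $x'_{*i}$, $x_c$, $x'_c$ of $X_*$, $X'_*$, $X$, $X'$.

(a) Apply \eqref{eq_row} to $a=x_{*i}+tx'_{*i}$ and $v=y_t$ for all $i,t$, at cost $3k$.
Then $L\supseteq(X_*+X'_*)Y^2$ and $M\supseteq X'_*YZ$.

(b) Put $z_t(\lambda)=z_{t1}+\lambda z_{t2}$, so that $z_t(\lambda)z_u(\mu)\in\Lambda_{tu}$ if and only if $\lambda=\mu$.
For $2\le c\le K$ apply \eqref{eq_row} to $a_t=x_c+tx_c'$ and $v_t=y_t+z_t(t)$, at total cost $(K-1)k$.
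For $t\ne u$, the products $a_tv_tz_u(t)$ and $a_uv_uy_t$ show that $M$ contains $x'_cy_tz_u(t)$ and $x'_cy_tz_u(u)$.
Hence it contains $x'_cy_tZ_u$.
The products $a_tv_tz_u(u)$ and $a_uv_uz_t(t)$ then give $\langle a_t,a_u\rangle z_t(t)z_u(u)$.
So $M\supseteq\langle x_c,x'_c\rangle Z_tZ_u$.

(c) For a couple $T$, identify $Z_T=\bigoplus_{t\in T}Z_t$ with $\kk^2\otimes\kk^2$, the first factor recording the index $i$ of $z_{ti}$.
Let
\[
 \sigma_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
 \sigma_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
 \sigma_3=\sigma_1\sigma_2,\quad D_i=\sigma_i\otimes\sigma_i .
\]
The $D_i$ are commuting involutions of $Z_T$.
Choose general $f_{T1},f_{T2},f_{T3}\in X_*\oplus X'_*$, put $a_T=x_1+(\min T)x_1'$, and define
\[
  \theta_T(z)=a_Tz+\sum_{i=1}^3f_{Ti}\,D_iz\qquad(z\in Z_T).
\]
For a common eigenvector $v$ of the $D_i$ we have $\theta_T(v)=av$ with $a\in A$.
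So \eqref{eq_row} adds all $\theta_T(Z_T)B$, at total cost at most $2k$.

Let $T,T'$ be nonadjacent couples.
Using a symplectic form on each factor of $Z_{T'}$, identify $Z_TZ_{T'}$ with $\mathfrak{gl}_2\otimes\mathfrak{gl}_2$.
Then $D_i$, acting on $Z_T$, becomes left multiplication by $\sigma_i\otimes\sigma_i$, and the sum of the four spaces $\Lambda_{tu}$ becomes $\mathfrak{sl}_2\otimes\mathfrak{gl}_2$.
Apply $\theta_T$ to the $Z_T$ factor of $\sigma_j\otimes\eta$, where $\eta\in\mathfrak{gl}_2$.
The result lies in $L$.
The matrices $\sigma_j$ and $\sigma_i\sigma_j$ for $i\ne j$ are traceless, while $\sigma_j^2=\pm1$.
Hence $f_{Tj}(1\otimes\sigma_j\eta)\in L$, and so $f_{Tj}Z_TZ_{T'}\subseteq L$.
The same holds for $f_{T'j}$, and these six forms span $X_*\oplus X'_*$.
It follows that $L$ contains $(X_*+X'_*)Z_TZ_{T'}$, and then also $\langle a_T,a_{T'}\rangle Z_TZ_{T'}=\langle x_1,x_1'\rangle Z_TZ_{T'}$.
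Finally, $\theta_T(z)y_u$ and (a) give $x_1'Z_Ty_u\subseteq M$.

Thus $M=S^3V$.
Apply Lemma~\ref{lem_rules}(4) with threshold $0$ and
\[
 L'=S^3B+A^2V+AE+\sum_{l=1}^N A_lB^2+(X_*+X'_*)Y^2 .
\]
The resulting subspace contains $L_*$.
The total cost is at most $h(3k)+(2N+K+7)k+O(1)$.
On the other hand $\dim A=2N+2K+6$, so $h(n)=h(3k)+(2N+2K+6)k+O(1)$.
This proves the proposition, with $a_0=2N+3$.
\end{proof}

\section{Sparse equations for a basis}\label{sect_sparse}

In this section $d=111$, the number $k$ is a sufficiently large multiple of $d$, and $\cV$ is a vector space of dimension $\nu=3k$.
Let $F$ be a symmetric trilinear form on $\cV$ such that, over $\CC$,
\begin{equation}\label{eq_robust}
\begin{aligned}
  \dim\ker\{\gamma\}&\le 3\nu/4 &&\text{for all } 0\ne\gamma\in\cV,\\
  \dim\ker\Gamma&\le0.45\nu &&\text{for all subspaces $\Gamma\subset\cV$ of dimension } 11 .
\end{aligned}
\end{equation}

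\subsection{Block matrices of polars}

It may happen that every polar of $F$ is singular.
We therefore use block matrices of polars, that is, blow-ups of a matrix space in the sense of \cite{IQS,DM}.
For a $d\times d$ matrix $\mathbf a=(\alpha_{ij})$ with entries in $\cV$, define
\[
  Q(\mathbf a)\colon\cV^d\to(\cV^*)^d,\qquad
  \mathbf b=(\beta_j)\longmapsto\Bigl(\sum_jF(\alpha_{ij},\beta_j,\cdot)\Bigr)_{i}.
\]
The following count of one incidence variety in two ways is familiar from the theory of geometric rank \cite{KMZ}.

\begin{lemma}\label{lem_blowup}
For general $\mathbf a,\mathbf a'$ the map $Q=Q(\mathbf a)$ is invertible.
Moreover, if $R=Q^{-1}Q(\mathbf a')$, then $\dim\ker f(R)\le\deg f$ for every nonzero polynomial $f$.
\end{lemma}

\begin{proof}
For $\mathbf b\ne0$ let $\langle\mathbf b\rangle$ be the span of its entries, and let $c(\mathbf b)=\dim\ker\langle\mathbf b\rangle$.
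The condition $Q(\mathbf a)\mathbf b=0$ imposes $\nu-c(\mathbf b)$ independent linear conditions on each row of $\mathbf a$.

We claim that the nonzero tuples with $c(\mathbf b)=c$ have codimension at least $dc$ in $\cV^d$.
We may assume $c\geq1$, and we split these tuples into three classes.
\begin{itemize}
\item Those with $\dim\langle\mathbf b\rangle\le10$ have codimension at least $(d-10)(\nu-10)\ge3d\nu/4\ge dc$.
\item If $c\le10$, all entries lie in $\ker\{\gamma\}$ for some $\gamma\ne0$. This has codimension at least $d\nu/4-\nu\ge10d$.
\item Otherwise $c\le0.45\nu$, and all entries lie in $\ker\Gamma$ for some $\Gamma$ of dimension $11$. This has codimension at least $0.55d\nu-11\nu\ge0.45d\nu$.
\end{itemize}
This proves the claim.

Hence the pairs $(\mathbf a,\mathbf b)$ with $\mathbf b\ne0$ and $Q(\mathbf a)\mathbf b=0$ form a set of dimension at most $d^2\nu$, which is the dimension of the space of all $\mathbf a$.
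So the locus where $\dim\ker Q(\mathbf a)\ge\kappa$ has codimension at least $\kappa$.
Thus a general $Q(\mathbf a)$ is invertible, and a general line $\mathbf a'-\lambda\mathbf a$ misses the locus for $\kappa=2$.
All complex eigenspaces of $R$ are therefore lines, and the lemma follows by factoring $f$.
\end{proof}

\subsection{The linear system}

\begin{proposition}\label{prop_sparse}
There is an absolute constant $D$ with the following property.
There exist linearly independent $\beta_1,\dotsc,\beta_k\in\cV$, a subspace $H\subset\cV$ of dimension at most $D$, and the data below.
\begin{enumerate}
\item A $(k-5d)\times k$ matrix $(\alpha_{ij})$ with entries in $H$, having at most $D$ nonzero entries in each row and column, such that the linear map
\[
  \cV^k\to(\cV^*)^{k-5d},\qquad (v_j)\longmapsto\Bigl(\sum_jF(\alpha_{ij},v_j,\cdot)\Bigr)_i
\]
is surjective and vanishes at $(\beta_j)$.
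\item Vectors $\alpha'_s\in H$ and indices $j(s)$ for $1\le s\le3k$, each index occurring at most $D$ times, such that the forms $F(\alpha'_s,\beta_{j(s)},\cdot)$ are a basis of $\cV^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Group the $k$ unknown vectors into $d$-tuples $\mathbf b_1,\dotsc,\mathbf b_{k/d}$.
Divide the tuples into five consecutive runs, each of length at least $\tau=\lfloor k/(5d)\rfloor\ge\nu/(30d)$.
Call the first index of each run \emph{initial}.
With $Q$ and $R$ from Lemma~\ref{lem_blowup}, consider the equations
\begin{equation}\label{eq_krylov}
  Q\mathbf b_t=Q(\mathbf a')\mathbf b_{t-1}\qquad(t\text{ not initial}).
\end{equation}
Let $\mathbf b^0$ be the solution with general initial tuples, so each run is a Krylov sequence $\mathbf b,R\mathbf b,R^2\mathbf b,\dotsc$.
Let $\Sigma$ be the span of its entries $\beta^0_1,\dotsc,\beta^0_k$.
We first prove (2) for these vectors, and then perturb them to make them independent.

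Fix $\gamma\ne0$ and a nonzero polynomial $f$ of degree less than $\tau$.
Write $(\ )_1$ for the first entry of a tuple.
By \eqref{eq_robust} and Lemma~\ref{lem_blowup}, the linear map
\[
  \mathbf b\longmapsto F\bigl(\gamma,(f(R)\mathbf b)_1,\cdot\bigr)
\]
has rank at least $\nu/4-\tau$.
So the tuples $\mathbf b$ on which it vanishes for some such $f$ have codimension at least $\nu/4-2\tau\ge\nu/5$.
The condition that all five initial tuples are of this kind has codimension at least $\nu$, whereas $[\gamma]$ has only $\nu-1$ parameters.
Hence, for general initial tuples,
\[
  \dim F(\gamma,\Sigma,\cdot)\ge\tau\qquad\text{for every }\gamma\ne0 .
\]
It follows that, for each $\gamma\neq0$, the condition $F(\gamma,\Sigma,\alpha)=0$ has codimension at least $\tau$ in $\alpha$.
As $30d\tau\ge\nu$, no $\gamma\ne0$ satisfies it for all of $30d$ general vectors $\alpha$.
So the forms $F(\alpha,\beta^0_j,\cdot)$, with $\alpha$ among these vectors, span $\cV^*$.
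Choose from them a basis $\xi_s=F(\alpha'_s,\beta^0_{j(s)},\cdot)$.
Each index $j$ occurs at most $30d$ times.

Next we choose, in order of increasing $t$, tuples $\delta_t\in\cV^d$ whose $k$ entries are linearly independent modulo $\Sigma$.
For $t$ not initial we require
\[
  \delta_t=R\delta_{t-1}+Q^{-1}\zeta_t ,
\]
where $\zeta_t\in(\cV^*)^d$ has at most $d$ nonzero coordinates in total with respect to the basis $(\xi_s)$.
We also require that each $\xi_s$ occurs in at most $2d$ of the $\zeta_t$.

Let $\Sigma'$ be spanned by $\Sigma$ and the entries already chosen, so $\dim\cV/\Sigma'\ge k+d$.
For initial $t$ the choice is clearly possible.
Otherwise let $O$ be the span of those $\xi_s$ used fewer than $2d$ times so far.
There have been at most $k$ uses, so $O^d$ has codimension at most $k/2$ in $(\cV^*)^d$.
As $\zeta$ varies in $O^d$, the tuple $R\delta_{t-1}+Q^{-1}\zeta$ sweeps out an affine subspace of $(\cV/\Sigma')^d$ of codimension at most $k/2$.
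The dependent tuples have codimension at least $k+1$.
So some $d\times d$ minor is a nonzero polynomial in the coordinates of $\zeta$.
It has degree at most $d$, so it stays nonzero when all but at most $d$ suitable coordinates are set to zero.
This gives $\zeta_t$.

Let $\zeta_t(\mathbf b)$ be obtained from $\zeta_t$ by replacing each $\xi_s$ by $F(\alpha'_s,\beta_{j(s)},\cdot)$, where the $\beta_j$ are the entries of the unknown $\mathbf b$.
Replace \eqref{eq_krylov} by the linear system
\[
  Q\mathbf b_t=Q(\mathbf a')\mathbf b_{t-1}+\epsilon\,\zeta_t(\mathbf b)\qquad(t\text{ not initial}).
\]
For $\epsilon=0$, and hence for small $\epsilon$, the corresponding linear map is bijective on the noninitial tuples.
In particular it is surjective.
The solution with initial tuples $\mathbf b^0_t+\epsilon\delta_t$ is $\mathbf b_t=\mathbf b^0_t+\epsilon\delta_t+O(\epsilon^2)$ for all $t$.
For small $\epsilon\ne0$ its entries are independent, even modulo $\Sigma$, and (2) still holds.

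The matrix of the system has at most $3d$ nonzero entries in each row and at most $2d+60d^3$ in each column.
Let $H$ be spanned by the entries of $\mathbf a,\mathbf a'$ and the $30d$ vectors $\alpha$.
\end{proof}

\section{Ranks of robust cubics}\label{sect_proof}

We now prove Theorem~\ref{thm_robust}.
Let $F\in S^3V$ be robust.
We may assume that $n$ is large.

\subsection{Constants and partitions}

With $D$ from Proposition~\ref{prop_sparse}, put
\[
  D'=D+4,\qquad \Delta=(D^2+6)D',\qquad K_0=3(D^2+1)(D')^2 .
\]
Since $d$ and $a_0(\Delta)$ are odd, we can write
\[
  n=3k+a_0(\Delta)+3+2K\quad\text{with } d\mid k \text{ and } K_0\le K<K_0+3d .
\]
Decompose $V=A\oplus B$ as in \S\ref{sect_model}; the graph will be chosen later.
The dimension of $A$ is bounded by an absolute constant.
Let $\cV=B^*\subset V^*$.
Restricting $F$ to $\cV$ lowers the rank of a polar by at most $2\dim A$.
It raises $\dim\ker\Gamma$ by at most $11\dim A$ when $\dim\Gamma=11$.
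So the restriction satisfies \eqref{eq_robust}, and we take the data of Proposition~\ref{prop_sparse}.

Let $J_i\subset\{1,\dotsc,k\}$ be the support of the $i$th row of $(\alpha_{ij})$.
Each $J_i$ meets fewer than $D^2$ others.
So we can colour the rows with colours $c=1,\dotsc,D^2$ in such a way that rows of one colour have disjoint supports.
Complete the supports of colour $c$ by singletons to a partition $\cP_c$ of $\{1,\dotsc,k\}$.

We also need a partition $\cP_0$ into parts $J$ of size at most $D'$ such that
\[
  \#\{s: j(s)\in J\}=3|J| .
\]
The integers $\#\{s:j(s)=j\}-3$ lie in $[-3,D]$ and add up to zero.
Order them by taking a negative one when the partial sum is positive, and a nonnegative one otherwise.
The partial sums stay in $[-3,D]$, so two of them agree within $D+4$ steps.
This gives one part; remove it and repeat.

Finally split $X=X_0\oplus X_1\oplus\dotsb\oplus X_{D^2}$ into summands of dimension at least $3(D')^2$.
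Write $Y_J=\langle y_j:j\in J\rangle$.

\subsection{The change of coordinates}

Consider a linear map $\iota\colon A^*\to V^*$ and elements
\begin{align*}
  w_i&\in X_c^*\otimes Y_{J_i}^* &&\text{for each row $i$, where $c$ is its colour,}\\
  w'_s&\in(X_*\oplus X_0)^*\otimes Y_J^* &&\text{for $1\le s\le 3k$, where $j(s)\in J\in\cP_0$.}
\end{align*}
For $w=\sum_j\chi_j\otimes y_j^*$ we call the $\chi_j$ its \emph{coefficients}.
For $\beta\in\cV^k$ we put
\[
  w[\beta]=\sum_jF(\iota\chi_j,\beta_j,\cdot)\in\cV^* .
\]
We require two properties.
\begin{enumerate}
\item[(S1)] The linear map $\beta\mapsto(w_i[\beta])_i$ is onto $(\cV^*)^{k-5d}$.
\item[(S2)] Its kernel contains a tuple $\beta$ of independent vectors for which the $w'_s[\beta]$ form a basis of $\cV^*$.
\end{enumerate}
Such data exist.
Let $\iota$ map every $X_c^*$ onto $H$, and lift the vectors $\alpha_{ij}$ and $\alpha'_s$ of Proposition~\ref{prop_sparse}.
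Together, (S1) and (S2) are an open condition, because the kernel of a surjective map varies continuously.
So we may take $\iota$, the $w_i$, and the $w'_s$ to be general.
We then also have the following.
\begin{enumerate}
\item[(G1)] $\iota(A^*)\oplus\cV=V^*$.
\item[(G2)] The coefficients of any one or two $w_i$ of the same colour are jointly linearly independent.
\item[(G3)] For $J\in\cP_0$, the $3|J|^2$ coefficients of the $w'_s$ with $j(s)\in J$ are linearly independent, and these $w'_s$ restrict to a basis of $(X_*\otimes Y_J)^*$.
\end{enumerate}

Fix $\beta$ as in (S2), and let $(\gamma_s)$ be the basis of $\cV$ dual to $(w'_s[\beta])$.
Choose a set $S$ of $2k$ indices such that the $\beta_j$ and the $\gamma_s$ with $s\in S$ form a basis of $\cV$.
Label the $2k$ variables $z_{ti}$ as $z_s$, $s\in S$, in any way, and let $B_{t(s)}$ be the block containing $z_s$.
Define $\phi_0\in\GL(V^*)$ by
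\[
  \phi_0|_{A^*}=\iota,\qquad \phi_0(y_j^*)=\beta_j,\qquad \phi_0(z_s^*)=\gamma_s .
\]
Let $\psi(\phi)=F(\phi\,\cdot,\phi\,\cdot,\phi\,\cdot)$ be the orbit map of $F$, defined on $\GL(V^*)$.
Let $L_F\subseteq S^3V$ be the common kernel of the following elements of $S^3V^*$:
\begin{equation}\label{eq_functionals}
  w_iy_j^*,\qquad w_iz_s^*,\qquad w'_{s'}z_s^*\quad(s'\ne s).
\end{equation}
Here $i$ runs over the rows, $1\le j\le k$, $s\in S$, and $1\le s'\le3k$.

\begin{lemma}\label{lem_transversal}
The orbit map $\psi$ meets $L_F$ transversally.
\end{lemma}

\begin{proof}
At $\psi(\phi_0)$ the functionals \eqref{eq_functionals} take the values $w_i[\beta](\beta_j)$, $w_i[\beta](\gamma_s)$, and $w'_{s'}[\beta](\gamma_s)$.
All of these vanish.
Now vary the $\beta_j$ and the $\gamma_s$ inside $\cV$.
Since $w_i[\beta]=0$, the derivatives of the first two families are the values of $w_i[\dot\beta]$ on a basis of $\cV$.
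By (S1) they can be prescribed arbitrarily, and they do not involve the $\dot\gamma_s$.
Once $\dot\beta$ is fixed, (S2) allows us to prescribe the derivatives of the third family by choosing the $\dot\gamma_s$.
\end{proof}

\subsection{Absorption}

\begin{lemma}\label{lem_final}
The subspace $L_F$ is $r$-absorbing with $r\le h(n)+O(1)$, where the implied constant is absolute.
\end{lemma}

\begin{proof}
Define a graph on $\{1,\dotsc,k\}$ as follows.
Join two indices if they lie in one part of some $\cP_c$, $0\le c\le D^2$.
For $s\in S$, also join $t(s)$ to every element of the part of $\cP_0$ that contains $j(s)$.
The degrees are at most $(D^2+1)D'+2D'+3D'=\Delta$.
We start from the subspace $L_*$ of Proposition~\ref{prop_large} for this graph.

For $c\ge1$ and $J\in\cP_c$, let $U_{c,J}\subseteq X_cY_J$ be the kernel of $w_i$ if $J$ is the support of a row $i$ of colour $c$, and the whole space otherwise.
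For $J\in\cP_0$, let $U_{0,J}\subseteq(X_*+X_0)Y_J$ be the common kernel of the $w'_s$ with $j(s)\in J$.
The dimensions of all these spaces add up to
\[
  (K+3)k-(k-5d)-3k=(K-1)k+5d .
\]

Each $U_{c,J}$ is spanned by products $xv$.
Indeed, by (G2) and (G3), in a suitable basis its equations are $\sum_{j\in J}x_{qj}^*y_j^*$, with distinct basis vectors $x_{qj}$.
Their common kernel is spanned by the monomials other than the $x_{qj}y_j$, together with the products $(x_{qj}+x_{qj'})(y_j-y_{j'})$.

Let $x\mapsto x'$ be a linear map $X_*\oplus X\to X'$ that is zero on $X_*$ and bijective on $X$.
Extend it to $(X_*+X)B$ and $(X_*+X)B^2$ through the first factor.
Put $\lambda_J=\min J$.
For each element $xv$ of a basis of $U_{c,J}$ consisting of products, apply \eqref{eq_row} to $a=x+\lambda_Jx'$ and $v$.
This is allowed because $Y_J^2\subseteq E$.
We obtain a subspace $L\supseteq L_*$ that contains $(u+\lambda_Ju')B$ for all $u\in U_{c,J}$.
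By Proposition~\ref{prop_large}, its total cost is at most $h(n)+O(1)$.

Since $X'YZ\subseteq L_*$, we have $U_{c,J}Z\subseteq L$.
For distinct parts $I,J\in\cP_c$, let $N_{c,I,J}$ be the projection of $U_{c,I}Y_J$ to $X_cY_IY_J$ along $X_*Y^2$.
As $X_*Y^2\subseteq L_*$, the space $L$ contains $G+\lambda_IG'$ for all $G\in N_{c,I,J}$.
We have
\[
  N_{c,I,J}+N_{c,J,I}=X_cY_IY_J .
\]
For $c=0$ both summands are the whole space, by (G3).
For $c\ge1$ their annihilators are zero or of the form $w_iY_J^*$ and $w_{i'}Y_I^*$, and these meet trivially by (G2).
Since $\lambda_I$ and $\lambda_J$ are distinct and nonzero, we conclude that
\[
  N_{c,I,J}\cap N_{c,J,I}\subseteq L\qquad\text{and}\qquad X'Y^2\subseteq L+XY^2 .
\]
For the second inclusion we also used $AY_J^2\subseteq AE$.

Give weight $-1$ to $X'$ and weight $0$ to the other summands of $V$.
All monomials of negative weight outside $X'Y^2$ already lie in $L_*$.
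So Lemma~\ref{lem_rules}(4) applies with threshold $-1$.
At no further cost, the subspace
\[
  L^\sharp=L_*+X'B^2+\sum_{c,J}U_{c,J}Z+\sum_{c,\ I\ne J}\bigl(N_{c,I,J}\cap N_{c,J,I}\bigr)
\]
is absorbing.

It remains to show $L_F\subseteq L^\sharp$, that is, that the annihilator of $L^\sharp$ lies in the span of \eqref{eq_functionals}.
The space $L^\sharp$ contains every monomial outside the direct sum of the spaces below, where $I\ne J$ are parts of $\cP_c$.
We treat these summands one at a time.
\begin{itemize}
\item On $X_cY_IY_J$ with $c\ge1$, the annihilator of $N_{c,I,J}\cap N_{c,J,I}$ is spanned by elements $w_iy_j^*$.
\item On $X_cY_Jz_s$ with $c\ge1$, the annihilator of $U_{c,J}z_s$ is zero or is spanned by some $w_iz_s^*$.
\item On $(X_*+X_0)Y_Jz_s$ with $J\in\cP_0$, the annihilator of $U_{0,J}z_s$ is spanned by the $w'_{s'}z_s^*$ with $j(s')\in J$.
If $s$ is one of these $s'$, then $Y_Jz_s\subseteq E$ by the choice of the graph, and the whole summand lies in $L^\sharp$.
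\end{itemize}
Hence $L_F\subseteq L^\sharp$, and Lemma~\ref{lem_rules}(1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_robust}]
By Lemmas~\ref{lem_transversal} and~\ref{lem_final}, some cubic in the orbit of $F$ has rank at most $h(n)+O(1)$.
Rank is constant on the orbit.
\end{proof}

\end{document}
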